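\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Petz recovery and optimal recovery of the vacuum\\ in two-dimensional conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly how well the vacuum of a two-dimensional conformal field theory on three adjacent intervals $ABC$ can be rebuilt from $AB$ by an operation on $B$. For central charge $c$ and cross ratio $\eta$, the fidelity of the Petz map is $(\cos\theta)^{c/3}$, where $\theta+\cot\theta=\pi/(2\eta)$, and a similar formula holds for every rotated Petz map. These functions were previously known only numerically and in limits. We also find the optimum over all recovery channels, which is $[\cosh(\frac14\ln(1-\eta))]^{-c/3}$. In particular, the Petz map is far from optimal. Both results come from a Riemann--Hilbert problem for the two-point function of free fermions, and hold for every conformal net.
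\end{abstract}

\section{Introduction}

A tripartite quantum state with small conditional mutual information $I(A{:}C|B)$ can be approximately rebuilt from its restriction to $AB$. Fawzi and Renner~\cite{FR} proved that some channel from $B$ to $BC$ achieves
\begin{equation}\label{eq:FR}
-\ln F\le\tfrac12 I(A{:}C|B)\,,
\end{equation}
where $F(\rho,\sigma)=\operatorname{tr}(\rho^{1/2}\sigma\rho^{1/2})^{1/2}$ is the fidelity between the true and the recovered state. The channel can be chosen as an average of rotated versions~\cite{JRSWW} of the Petz map~\cite{Petz}. The best value of $F$ over all channels is called the fidelity of recovery~\cite{SW}. Recovery maps are built from modular data, so they also make sense for the type III algebras of quantum field theory~\cite{FHSW,HLM}.

The basic field-theoretic example is the vacuum of a two-dimensional conformal field theory, restricted to three adjacent intervals. We set
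\begin{equation}
\eta=\frac{|A|\,|C|}{|AB|\,|BC|}\in(0,1)\,,\qquad s=-\ln(1-\eta)\,,
\end{equation}
such that the usual entropy formula gives $I(A{:}C|B)=cs/3$. Vardhan, Wei and Zou~\cite{VWZ} argued that the fidelity of each rotated Petz map depends only on $c$ and $\eta$, and evaluated it on critical spin chains. For the unrotated map they found $-\ln F\approx0.07\,c\,\eta^2$ at small $\eta$ and $-\ln F\approx cs/9$ as $\eta\to1$, well below the bound~\eqref{eq:FR}. To our knowledge the exact functions have remained unknown, and the fidelity of recovery has not been determined for any conformal field theory.

We solve both problems by conformal welding, which we phrase as a Riemann--Hilbert problem like the one that Cadamuro, Fr\"ob and P\'erez-Nadal~\cite{CFP}, following Carleman~\cite{Carleman}, used for modular Hamiltonians of free fermions. There, the resolvent of a two-point function is obtained from a Riemann--Hilbert problem with a jump across the interval. A fidelity involves two states, and the corresponding problem has a jump combined with a shift along the interval. It can still be solved in closed form, and its solution controls all conformal theories at once.

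Concretely, let $\A$ be a diffeomorphism covariant local net on the circle $\R\cup\{\infty\}$, with vacuum $\omega=\ip{\Omega}{\cdot\,\Omega}$ and central charge $c$. Let $A,B,C,D$ be four consecutive intervals that fill the circle. In the Heisenberg picture, a \emph{recovery channel} is a normal unital completely positive map $\beta\colon\A(ABC)\to\A(AB)$ that does not act on $A$:
\begin{equation}\label{eq:channel}
\beta|_{\A(A)}=\id\,,\qquad \beta\big(\A(A'BC)\big)\subset\A(A'B)
\end{equation}
for every subinterval $A'\subset A$ adjacent to $B$. If the net is strongly additive, the second condition follows from the first. We write $F(\beta)$ for the fidelity between $\omega$ and $\omega\circ\beta$ on $\A(ABC)$. The rotated Petz channel $\beta_\lambda$, $\lambda\in\R$, is given on $\A(BC)$ in terms of modular operators and conjugations by
\begin{equation}\label{eq:petz}
\beta_\lambda=\Ad\big(\Delta_B^{i\lambda/2}J_BJ_{BC}\Delta_{BC}^{-i\lambda/2}\big)\,.
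\end{equation}
Its extension to $\A(ABC)$, which is unique for strongly additive nets, is constructed in section~\ref{sec:nets}. We prove:

\begin{theorem}\label{thm:petz}
For every conformal net, every $\eta\in(0,1)$ and every $\lambda\in\R$,
\begin{equation}
F(\beta_\lambda)=(\cos\theta_\lambda)^{c/6}\,,
\end{equation}
where $\theta_\lambda\in(0,\pi/2)$ is the unique solution of
\begin{equation}\label{eq:theta}
\theta_\lambda+\cot\theta_\lambda=\frac\pi2+\frac{\pi(1-\eta)}{\eta\,(1+e^{\pi\lambda})}\,.
\end{equation}
\end{theorem}

The Petz channels turn out to be geometric, while a general channel may involve arbitrary operators of the theory. Nevertheless, the optimum is just as universal:

\begin{theorem}\label{thm:opt}
For every conformal net and every $\eta\in(0,1)$, the supremum over all recovery channels is
\begin{equation}
F_{\mathrm{opt}}=\sup_\beta F(\beta)=\Big(\cosh\frac s4\Big)^{-c/6}\,.
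\end{equation}
It is approached by channels induced by diffeomorphisms that fix $A$ pointwise and map $BC$ onto $B$.
\end{theorem}

These statements concern a single chirality. For a conformal net in two dimensions~\cite{KL}, we let $\A(I)$ be the algebra of the double cone with base $I$, and obtain:

\begin{corollary}\label{cor:2d}
For a two-dimensional conformal net with central charges $c_\pm$,
\begin{equation}
F(\beta_\lambda)=(\cos\theta_\lambda)^{c_+/6}(\cos\theta_{-\lambda})^{c_-/6}\,,\qquad
F_{\mathrm{opt}}=\Big(\cosh\frac s4\Big)^{-(c_++c_-)/6}\,.
\end{equation}
If $c_+=c_-=c$, the best rotation is $\lambda=0$, and
\begin{align}
-\ln F(\beta_0)&=\frac{2c}{3\pi^2}\eta^2+O(\eta^4)\,, & -\ln F_{\mathrm{opt}}&=\frac{c}{96}\eta^2+O(\eta^3) &&(\eta\to0)\,,\\
-\ln F(\beta_0)&=\frac c9\Big(s-\ln\frac{3\pi}2\Big)+o(1)\,, & -\ln F_{\mathrm{opt}}&=\frac c{12}s-\frac c3\ln2+o(1) &&(\eta\to1)\,.
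\end{align}
\end{corollary}

Since $2/(3\pi^2)\approx0.068$, this explains the observations of~\cite{VWZ}. At small $\eta$ the error of the Petz map exceeds the optimal one by the factor $64/\pi^2$. Moreover, for the conformal vacuum the constant $\frac12$ in~\eqref{eq:FR} can be replaced by $\frac14$, and by nothing smaller.

The passage from free fermions, which have $c=1$, to general $c$ rests on the following lemma. It also follows from the welding formula of Fewster and Hollands~\cite{FH19}, but we give a short direct proof.

\begin{lemma}\label{lem:c}
Let $\chi_0,\chi_1,\chi_2$ be smooth diffeomorphisms of the circle, and let $g_{jk}(c)=\ip{U(\chi_j)^*\Omega}{U(\chi_k)^*\Omega}$ in the vacuum representation of central charge $c$. Then $|g_{jk}(c)|=|g_{jk}(1)|^c$. If all $|g_{jk}(1)|$ are sufficiently close to $1$, depending only on $c$, then $b(c)=g_{01}(c)g_{12}(c)g_{20}(c)$ satisfies $b(c)=b(1)^c$ with the principal branch.
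\end{lemma}

The proofs are organized as follows. In section~\ref{sec:nets} we express both fidelities through vectors $U(\chi)^*\Omega$. In section~\ref{sec:rh} we use the Riemann--Hilbert problem to continue these vectors holomorphically from diffeomorphisms to curves in the complex plane. This yields a criterion for optimality: the parts of the curve on which operators act must be straight. In section~\ref{sec:fid} we construct the two optimal curves, evaluate the overlaps, and so prove the theorems and the corollary. Section~\ref{sec:outlook} is an outlook, and Lemma~\ref{lem:c} is proven in appendix~\ref{app}.

Several ingredients are due to others. That Petz maps of half-sided inclusions are translations was noted in~\cite{FHSW}. Attaching vectors to parametrized curves is Segal's idea~\cite{Segal}, and conformal welding was used for vacuum expectation values of diffeomorphisms in~\cite{FH19}. The optimal curves appear, in other coordinates, as minimizers of the Loewner energy~\cite{Wang,MRW,Mesikepp}, although we do not use that theory.

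\section{Nets, channels and recovered states}\label{sec:nets}

We first collect the known results that we need. Conformal nets satisfy Haag duality $\A(I)'=\A(I')$, where $I'$ is the complementary interval, and $\A(I)$ is generated by the algebras of intervals compactly contained in $I$. The modular conjugation of a half-line is the reflection at its endpoint, and $\Delta^{it}$ acts for $(-\infty,0)$ as $x\mapsto e^{2\pi t}x$~\cite{GF,BGL}. Diffeomorphisms are represented projectively, with $\Ad U(\chi)\,\A(I)=\A(\chi I)$, and $U(\chi)\in\A(I)$ if $\chi$ is the identity outside $I$.

The flow of a smooth real vector field $f$ is implemented by $e^{itT(f)}$, where $T(1)=P\ge0$ generates translations. If only $\sum_n|\hat f_n|(1+|n|^{3/2})<\infty$ for the Fourier coefficients on the circle, then $T(f)$ is still essentially self-adjoint on vectors of finite energy, and convergence in this norm implies strong convergence of $e^{itT(f)}$~\cite{CW}. This covers piecewise smooth $C^1$ fields, which we always approximate by mollifying near their kinks. For smooth compactly supported $f\ge0$ one has~\cite{FH05}
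\begin{equation}\label{eq:qei}
T(f)\ge-\frac c{12\pi}\int\big[(\sqrt f)'\big]^2dx\,.
\end{equation}
This extends to piecewise smooth $C^1$ fields, because convolution does not increase the integral. Finally, the fidelity of two vector states on a von Neumann algebra $\mathfrak M$ is~\cite{Uhlmann,Alberti}
\begin{equation}\label{eq:uhlmann}
\sup\big\{|\ip{\xi}{d\,\xi'}|:\ d\in\mathfrak M',\ \|d\|\le1\big\}\,.
\end{equation}

For the Petz channel we choose the coordinate such that
\begin{equation}\label{eq:chart}
B=(-\infty,-a)\,,\quad C=(-a,0)\,,\quad D=(0,b)\,,\quad A=(b,\infty)\,,\qquad \eta=\frac a{a+b}\,.
\end{equation}
Composing the dilations and reflections in~\eqref{eq:petz}, we find that $\beta_\lambda$ acts on $\A(BC)$ as the translation $x\mapsto x-\tau$ with
\begin{equation}\label{eq:tau}
\tau=a(1+e^{\pi\lambda})\,.
\end{equation}
Let $f$ be smooth on $\R$, equal to $1$ near $(-\infty,0]$ and to $0$ near $[b,\infty)$. On the circle it is piecewise smooth and $C^1$, since the field $1$ has a double zero at $\infty$. Its flow at time $-\tau$ is a map $\varphi$ with
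\begin{equation}\label{eq:phi}
\varphi(x)=x\quad\text{on }A\,,\qquad\varphi(x)=x-\tau\quad\text{on }BC\,.
\end{equation}
We define $\beta_\lambda=\Ad e^{-i\tau T(f)}$ on $\A(ABC)$. By approximation, it acts as $\varphi$ on the algebra of each bounded interval. By Haag duality, it also maps the algebra of each complementary interval onto that of its image. Hence it extends~\eqref{eq:petz}, and it satisfies~\eqref{eq:channel} because $\tau>a$. The recovered state is represented by the vector $e^{i\tau T(f)}\Omega$.

For a general channel we need Kraus operators with a controlled localization. Given unit vectors $\xi,\xi'$, we set
\begin{equation}\label{eq:N}
N(\xi,\xi')=\inf_E\,\sup\Big|\sum_j\ip{\xi}{d_jk_j\xi'}\Big|\,.
\end{equation}
Here $E$ runs over the subintervals of $D$ adjacent to $C$. The supremum is over all families $d_j\in\A(D)$ and $k_j\in\A(BCE)$ with $\sum d_jd_j^*\le1$ and $\sum k_j^*k_j\le1$. Note that $N$ is $1$-Lipschitz in each argument.

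\begin{lemma}\label{lem:kraus}
Let $\psi$ be a smooth diffeomorphism with $\psi=\id$ on $A$ and $\psi(BC)=B$. Then $F(\beta)\le N(\Omega,U(\psi)^*\Omega)$ for every recovery channel $\beta$.
\end{lemma}

\begin{proof}
Write $\beta=\beta'\circ\Ad U(\psi)$. Then $\beta'$ maps $\A(AB)$ to itself, is the identity on $\A(A)$, and preserves $\A(A'B)$. Fix a proper subinterval $A'$ and an interval $E$ as above. Put $E_0=\psi(E)$, and let $K$ be the complement of $BE_0$, so that $K\supset A$ is adjacent to $B$.

Choose a smooth $\chi$ with $\chi=\id$ on $A'B$ and $\chi(K)=A$, and define on $\A(KB)$
\begin{equation}
\tilde\beta=\Ad U(\chi)^*\circ\beta'\circ\Ad U(\chi)\,.
\end{equation}
This map is the identity on $\A(K)$. It equals $\beta'$ on $\A(A'B)$, since $U(\chi)$ commutes with that algebra. Both maps are $\A(A)$-bimodule maps, because $\A(A)$ lies in their multiplicative domains. Conjugating with diffeomorphisms supported in $A$, we see that they agree on $\A(A''B)$ for every proper subinterval $A''\subset A$ adjacent to $B$. By normality they agree on $\A(AB)$.

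Being normal and completely positive, $\tilde\beta$ has the form $\tilde\beta(x)=\sum\tilde k_j^*x\tilde k_j$ with bounded operators $\tilde k_j$. For $x\in\A(K)$ we obtain $\sum[x,\tilde k_j]^*[x,\tilde k_j]=0$, so $\tilde k_j\in\A(K)'=\A(BE_0)$. With $k_j=U(\psi)^*\tilde k_jU(\psi)\in\A(BCE)$, the state $\omega\circ\beta$ is therefore represented by the vector $\bigoplus_jk_jU(\psi)^*\Omega$. Applying~\eqref{eq:uhlmann} to this vector and $\Omega\oplus0\oplus\cdots$ bounds $F(\beta)$ by the supremum in~\eqref{eq:N}, for every $E$.
\end{proof}

\section{Riemann--Hilbert problem}\label{sec:rh}

Let $\mathcal C$ be the set of embeddings $\Gamma$ of the circle into the Riemann sphere of Sobolev class $W^{2,3/2}$. These are $C^1$ curves with non-vanishing derivative. They form an open subset of a complex Banach manifold, in which the smooth curves are dense. The orientation-preserving diffeomorphisms of the circle in $\mathcal C$ form a topological group $\mathcal G$. An element of $\mathcal G$ that is the identity outside an interval is a limit of smooth diffeomorphisms compactly supported in that interval, and the image of one point can be kept fixed in this approximation.

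Given $\Gamma\in\mathcal C$ and $g\in L^2(\R)$, we look for functions $g_+$ and $g_-$ in the Hardy--Smirnov spaces of the left and right sides of $\Gamma$ with the jump
\begin{equation}\label{eq:jump}
\sqrt{\Gamma'}\,(g_+-g_-)\circ\Gamma=g\,.
\end{equation}
By the Sokhotski--Plemelj formula the unique solution is a Cauchy integral. The projection $C_\Gamma\colon g\mapsto\sqrt{\Gamma'}\,g_+\circ\Gamma$ has the kernel
\begin{equation}\label{eq:cauchy}
C_\Gamma(x,y)=\frac12\delta(x-y)+\frac1{2\pi i}\,\mathrm{p.v.}\,\frac{\sqrt{\Gamma'(x)}\sqrt{\Gamma'(y)}}{\Gamma(y)-\Gamma(x)}\,,
\end{equation}
and we call its range $H(\Gamma)$. If $\bar\Gamma$ is the complex conjugate curve, Cauchy's theorem shows that $\ker C_\Gamma=H(\bar\Gamma)^\perp$.

The difference $C_\Gamma-C_\id$ is a Hilbert--Schmidt operator that depends holomorphically on $\Gamma$. To see this, we use M\"obius covariance to pass to the unit circle and a bounded curve. There its kernel is bounded by a constant times $1$ plus the average of $|\Gamma''|$ between $x$ and $y$, locally uniformly in $\Gamma$. By Young's inequality, the average over arcs of length $\ell$ has $L^2$ norm $O(\ell^{-1/6})\|\Gamma''\|_{3/2}$, which is square integrable in $\ell$. The kernel is thus locally bounded in $L^2$ and pointwise holomorphic in $\Gamma$, which proves the claim. It follows that for $\Gamma$ near a given $\Gamma_0$, the space $H(\Gamma)$ is the graph of a small Hilbert--Schmidt operator $Z_\Gamma\colon H(\Gamma_0)\to H(\Gamma_0)^\perp$, holomorphic in $\Gamma$.

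For the free chiral Dirac field $\Psi$, each space $H(\Gamma)$ determines a quasi-free vector in Fock space, up to a factor. We use three standard facts about these vectors~\cite{PS}. For a smooth diffeomorphism, the vector of $H(\chi)$ is $U(\chi)^*\Omega$. The vectors of the graphs of $Z$ and $Z'$ can be normalized to have the scalar product $\det(1+Z^*Z')$. If $H'$ and $H^\perp$ are complementary, the vectors of $H$ and $H'$ are not orthogonal, and the normalized matrix element of $\Psi^*(x)\Psi(y)$ between them is the kernel of
\begin{equation}\label{eq:resolvent}
1-\Pi'(\Pi+\Pi'-1)^{-1}\,,
\end{equation}
where $\Pi,\Pi'$ are the orthogonal projections onto $H,H'$. The second term is the projection onto $H'$ along $H^\perp$. For $H=H(\bar\Gamma)$ and $H'=H(\Gamma)$ it equals $C_\Gamma$, so the Riemann--Hilbert problem computes the resolvent in~\eqref{eq:resolvent}.

We now transfer these vectors to an arbitrary net.

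\begin{lemma}\label{lem:xi}
The rays $\xi(\chi)=U(\chi)^*\Omega$ extend from smooth diffeomorphisms to a continuous family of rays $\xi(\Gamma)$, $\Gamma\in\mathcal C$, with the following properties.
\begin{enumerate}
\item[(i)] The ray $\xi(\Gamma)$ depends only on $H(\Gamma)$. The moduli of overlaps of unit vectors are the $c$-th powers of those of the free fermion.
\item[(ii)] For smooth $\chi$ we have $\xi(\Gamma\circ\chi)=U(\chi)^*\xi(\Gamma)$.
\item[(iii)] Locally, there are representatives that depend holomorphically on $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A smooth curve can be written as $\Gamma=W\circ\chi$, where $W$ maps the upper half-plane conformally onto the left side of $\Gamma$, and $\chi$ is smooth by the Kellogg--Warschawski theorem. Then $H(\Gamma)=H(\chi)$, and we set $\xi(\Gamma)=\xi(\chi)$. Properties (i) and (ii) hold for smooth curves, the first by Lemma~\ref{lem:c}. Since the fermionic rays are continuous on $\mathcal C$, property (i) shows that the rays $\xi(\Gamma)$ extend by continuity, and both properties persist.

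Near $\Gamma_0$, let $\xi(\Gamma_0)$ be a unit vector and normalize the others by $\ip{\xi(\Gamma_0)}{\xi(\Gamma)}=1$. The second part of Lemma~\ref{lem:c} and continuity give
\begin{equation}
\ip{\xi(\Gamma)}{\xi(\Gamma')}=\det(1+Z_\Gamma^*Z_{\Gamma'})^c\,.
\end{equation}
Hence $\xi(\Gamma')$ is locally bounded and weakly holomorphic, and so it is holomorphic.
\end{proof}

Flows of mollified vector fields converge in $\mathcal G$. Therefore $\xi(\rho_t)=e^{-itT(v)}\Omega$ also for the flow $\rho_t$ of a piecewise smooth $C^1$ field $v$. In particular, the Petz channel recovers the state of $\xi(\varphi)$. Unless holomorphy is used, we take all representatives to be unit vectors.

Suppose now that $W_+$ and $W_-$ map the upper and lower half-planes conformally onto the two sides of a curve, with boundary values in $\mathcal C$. For a parametrization $\Gamma=W_\pm\circ\chi_\pm$ of this curve with $\chi_\pm\in\mathcal G$, conformal invariance of the Hardy--Smirnov spaces gives
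\begin{equation}\label{eq:weld}
\xi(\Gamma)=\xi(\chi_+)\,,\qquad\xi(\bar\Gamma)=\xi(\chi_-)\,.
\end{equation}
For $\Gamma=W_-$ these are $\xi(\psi)$ and $\Omega$, where $\psi=W_+^{-1}\circ W_-$, and~\eqref{eq:jump} is the Riemann--Hilbert problem with shift $\psi$. In particular, $\ip\Omega{\xi(\psi)}\ne0$. By~\eqref{eq:cauchy} and~\eqref{eq:resolvent}, the fermionic two-point function between these two vectors, continued to the lower half-plane, is
\begin{equation}
\frac1{2\pi i}\frac{\sqrt{W_-'(z)}\sqrt{W_-'(z')}}{W_-(z)-W_-(z')}=\frac1{2\pi i}\Big[\frac1{z-z'}+\frac{z-z'}{12}\{W_-,z\}+\cdots\Big]\,,
\end{equation}
with the Schwarzian derivative $\{W,z\}$. The stress tensor $T=\frac i2{:}(\Psi^*\partial\Psi-\partial\Psi^*\Psi){:}$ thus has the normalized matrix element $-\{W_-,z\}/(24\pi)$. Using Lemma~\ref{lem:xi}(i) to pass to general $c$, we obtain
\begin{equation}\label{eq:var}
\frac d{d\epsilon}\ln|\ip{\xi(\rho_\epsilon)}{\xi(\psi)}|\,\Big|_{\epsilon=0}=\frac c{24\pi}\lim_{y\to0^+}\im\int v(x)\,\{W_-,x-iy\}\,dx\,.
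\end{equation}
The limit exists because the shift by $-iy$ replaces $T(v)\Omega$ by $e^{-yP}T(v)\Omega$.

We come to the criterion for optimality. Fix a smooth function $h$ that equals $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$. Consider the curves
\begin{equation}\label{eq:family}
\Gamma(x)=x+t\,h(x)+u(x)\,,\qquad t\in\mathbb C\,,\quad u\in W_0^{2,3/2}\big((0,1);\mathbb C\big)\,,
\end{equation}
which consist of two horizontal half-lines joined by an arc.

\begin{lemma}\label{lem:opt}
Let $\Gamma$ be joined to the identity by a continuous path in $\mathcal C$ of curves of the form~\eqref{eq:family}.
\begin{enumerate}
\item[(a)] If $t=0$ along the path, then for all $d\in\A([0,1]')$
\begin{equation}
\ip{\xi(\bar\Gamma)}{d\,\xi(\Gamma)}=\ip{\xi(\bar\Gamma)}{\xi(\Gamma)}\,\omega(d)\,.
\end{equation}
\item[(b)] If $\im t>0$ except at the starting point, then
\begin{equation}
N\big(\xi(\bar\Gamma),\xi(\Gamma)\big)=|\ip{\xi(\bar\Gamma)}{\xi(\Gamma)}|\,,
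\end{equation}
where $N$ is formed with the intervals $D=(-\infty,0)$ and $BC=(1,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For small real $u\in C_c^\infty((0,1))$, the curve is a diffeomorphism and $U(\Gamma)$ commutes with $d$, so the identity holds. By continuity it holds for all small real $u$. For holomorphic representatives both sides are holomorphic in $u$, and the identity does not depend on the choice of representatives. It therefore continues along the path.

(b) If the operators $d$ and $k$ had disjoint supports, we could continue in $t$ and obtain the matrix element $\ip\Omega{d\,e^{itP}k\,\Omega}$. Since they overlap near $\infty$, we first cut off the translation there. Let
\begin{equation}
f_L(x)=(1-x^2/L^2)^2\quad\text{for }|x|\le L\,,\qquad f_L(x)=0\quad\text{otherwise}\,.
\end{equation}
A dilation, which fixes $\Omega$, maps $T(f_L)$ to $T(f_1)/L$. By~\eqref{eq:qei}, $e^{itT(f_L)}$ is thus bounded and holomorphic for $\im t>0$ and strongly continuous up to real $t$. Moreover,
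\begin{equation}\label{eq:norm}
\|e^{itT(f_L)}\|\le1+o(1)\,,\qquad\ip\Omega{e^{itT(f_L)}\Omega}=1+o(1)\qquad(L\to\infty)\,.
\end{equation}

Let $\rho_t$ be the flow of $f_L$. On $[-L,L]$ the field is a polynomial. For bounded complex $t$ and large $L$, the flow is therefore defined and holomorphic in $t$ on this interval, and also on any fixed bounded subset of $\mathbb C$. It is the identity for real $|x|\ge L$. Define
\begin{equation}
\Gamma_1(x)=x+h(x)\,[\rho_t(x)-x]+u(x)\,,\qquad\Gamma_2=\rho_{-t}\circ\Gamma_1\,.
\end{equation}
Then $\Gamma_1=\id$ on $(-\infty,0)$, while $\Gamma_2=\id$ on $(1,\infty)$ and on $(-\infty,-L)$.

By scaling, $\rho_t(x)-x$ and its first two derivatives are $O(1)$, $O(L^{-1})$ and $O(L^{-2})$. Hence the second derivatives of $\Gamma_1$ and $\Gamma_2$ in the coordinate $1/x$ stay bounded near $\infty$. On bounded sets $\rho_t(x)\to x+t$ with all derivatives. Dominated convergence gives
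\begin{equation}\label{eq:conv}
\Gamma_1\to\Gamma\,,\qquad\Gamma_2\to\Gamma-t\qquad\text{in }\mathcal C\,,
\end{equation}
uniformly along the path. For large $L$, both $\Gamma_1$ and $\Gamma_2$ are thus holomorphic $\mathcal C$-valued functions of $(t,u)$ near the path.

Let $E=(-\infty,-2L)$, $d\in\A(D)$ and $k\in\A(BCE)$. We claim that
\begin{equation}\label{eq:identity}
\ip{\xi(\bar\Gamma_1)}{dk\,\xi(\Gamma_2)}\,\ip\Omega{e^{itT(f_L)}\Omega}=\ip{\xi(\bar\Gamma_1)}{\xi(\Gamma_2)}\,\ip\Omega{d\,e^{itT(f_L)}k\,\Omega}\,.
\end{equation}
Suppose first that $t$ and $u$ are small and real, that $u\in C_c^\infty((0,1))$, and that $f_L$ is mollified. Then $\Gamma_1$ and $\Gamma_2$ are smooth diffeomorphisms. The operator $U(\Gamma_1)$ commutes with $d$, the operator $U(\Gamma_2)$ commutes with $k$, and $U(\Gamma_1)U(\Gamma_2)^*$ equals $e^{itT(f_L)}$ up to a phase. This proves~\eqref{eq:identity} in that case, and by continuity for $f_L$ itself and all small real $(t,u)$. We continue first to small complex $u$, then to small $t$ in the upper half-plane by uniqueness of boundary values, and finally along the path. This proves the claim.

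For families $d_j,k_j$ as in~\eqref{eq:N}, the Cauchy--Schwarz inequality gives
\begin{equation}
\Big|\sum_j\ip\Omega{d_je^{itT(f_L)}k_j\Omega}\Big|\le\|e^{itT(f_L)}\|\,.
\end{equation}
We insert this into~\eqref{eq:identity} and let $L\to\infty$, using~\eqref{eq:norm}, \eqref{eq:conv} and $\xi(\Gamma-t)=\xi(\Gamma)$. All errors are uniform in the families, so $N\le|\ip{\xi(\bar\Gamma)}{\xi(\Gamma)}|$. The choice $d_1=k_1=1$ gives equality.
\end{proof}

We will use the lemma in the parametrization of the lower half-plane. Suppose that $\Gamma=W_\pm\circ\chi_\pm$ as in~\eqref{eq:weld}, and let $\psi=\chi_+\circ\chi_-^{-1}$. Choose smooth $\chi_n\to\chi_-^{-1}$ that agree with $\chi_-^{-1}$ at the points $\chi_-(0)$, $\chi_-(1)$ and $\chi_-(\infty)$. Then $U(\chi_n)^*\xi(\bar\Gamma)\to\Omega$ and $U(\chi_n)^*\xi(\Gamma)\to\xi(\psi)$ as rays. The two parts of the lemma therefore give, respectively,
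\begin{equation}\label{eq:criterion}
\sup_{d\in\A(D),\,\|d\|\le1}|\ip\Omega{d\,\xi(\psi)}|=|\ip\Omega{\xi(\psi)}|\,,\qquad N\big(\Omega,\xi(\psi)\big)=|\ip\Omega{\xi(\psi)}|\,,
\end{equation}
where the intervals are now the images under $\chi_-$ of those in the lemma.

\section{Optimal fidelity and Petz fidelity}\label{sec:fid}

In each of the two problems, the shift is prescribed on part of the circle. We glue the two half-planes along that part, and map the resulting surface conformally such that the remaining boundary becomes straight.

\subsection*{Proof of Theorem~\ref{thm:opt}}

We choose the coordinate such that $A=(-\infty,0)$, $B=(0,p^2)$ and $BC=(0,q^2)$, with $0<p<q$. Then $q/p=e^{s/2}$, and we set
\begin{equation}
\kappa=\frac{q-p}{q+p}=\tanh\frac s4\,.
\end{equation}
Gluing along $A$ by the identity gives the slit plane $\mathbb C\setminus[0,\infty)$, which $\zeta=\sqrt z$ maps onto the upper half-plane. Consider the Schwarz--Christoffel map
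\begin{equation}\label{eq:wopt}
w=\frac12\Big[\frac q{\zeta+q}-\frac p{\zeta-p}+\kappa\ln\frac{\zeta-p}{\zeta+q}\Big]\,,\qquad\frac{dw}{dz}=\frac{(p+q)^2}{4(\zeta-p)^2(\zeta+q)^2}\,.
\end{equation}
It sends the boundary segment $-q<\zeta<p$ onto the two sides of the half-line $1+t+[0,\infty)$, where
\begin{equation}
t=\kappa\Big(\frac{i\pi}2-\frac s4\Big)\,,\qquad\im t>0\,.
\end{equation}
It sends the rest of the boundary onto the two sides of $(-\infty,0]$, and the upper half-plane conformally onto the complement of these two half-lines.

Let $W_\pm$ be the restrictions of $w$ to the upper and lower halves of the $z$-plane. They map onto the two sides of the curve made up of the half-lines and the arc $w(A)$. The shift $\psi_*=W_+^{-1}\circ W_-$ is the identity on $A$ and maps $BC$ onto $B$.

We check the regularity in local coordinates $y$ on the circle and on the sphere. At $z=0$ and $z=\infty$, the maps $W_\pm$ are analytic in $\sqrt y$ and have the form $\mathrm{const}+\mathrm{const}'\,y+O(y^{3/2})$ with $\mathrm{const}'\ne0$. At the poles $z=p^2$ and $z=q^2$, the first correction to the linear term is $O(y^2\ln y)$. The second derivatives are thus $O(|y|^{-1/2})$, so $W_\pm\in\mathcal C$ and $\psi_*\in\mathcal G$.

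We parametrize the arc by $[0,1]$, as a smooth function of the M\"obius coordinate on $A$ and with unit speed at both ends. This gives a curve of the form~\eqref{eq:family}. The above bounds are locally uniform in $s\ge0$, so by dominated convergence the curve depends continuously on $s$. At $s=0$ the map $w$ is a M\"obius function of $z$, and the curve is the identity. Hence Lemma~\ref{lem:opt}(b) and the second equation of~\eqref{eq:criterion} apply.

Call $\psi\in\mathcal G$ admissible if $\psi=\id$ on $A$ and $\psi(BC)=B$. For smooth admissible $\psi$, the map $\Ad U(\psi)$ is a recovery channel, and~\eqref{eq:uhlmann} and Lemma~\ref{lem:kraus} give
\begin{equation}
|\ip\Omega{\xi(\psi)}|\le F(\Ad U(\psi))\le F_{\mathrm{opt}}\le N\big(\Omega,\xi(\psi)\big)\,.
\end{equation}
The outer bounds extend to all admissible $\psi$ by continuity, and they coincide at $\psi_*$. Therefore
\begin{equation}\label{eq:max}
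F_{\mathrm{opt}}=\max_{\psi\text{ admissible}}|\ip\Omega{\xi(\psi)}|=|\ip\Omega{\xi(\psi_*)}|\,,
\end{equation}
and the optimum is approached by the smooth approximants of $\psi_*$.

To evaluate it, let $v$ be smooth and supported near $q^2$ with $v(q^2)=1$, and let $\rho_\epsilon$ be its flow. If the endpoint $q^2$ is moved to $\rho_\epsilon(q^2)$, the admissible maps become $\psi\circ\rho_\epsilon^{-1}$, and the optimum becomes $\max_\psi|\ip{\xi(\rho_\epsilon)}{\xi(\psi)}|$. This is a Lipschitz function of $\epsilon$, since $\Omega$ is in the domain of $T(v)$. At $\epsilon=0$ it touches the differentiable function $|\ip{\xi(\rho_\epsilon)}{\xi(\psi_*)}|$ from above. Thus $F_{\mathrm{opt}}$ is locally Lipschitz in $s$, and wherever it is differentiable its logarithmic derivative is given by~\eqref{eq:var}.

Near $z=q^2$ in the lower half-plane we have $\zeta=-\sqrt z$ with the principal root, so
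\begin{equation}
W_-'(z)=\mathrm{const}\,\frac{e^{g(z)}}{(z-q^2)^2}\,,\qquad g(z)=2\ln\frac{\sqrt z+q}{\sqrt z+p}\,.
\end{equation}
The Schwarzian derivative is therefore real on the real axis near $q^2$. It has a simple pole there, with residue $2g'(q^2)=-\kappa/q^2$. Equation~\eqref{eq:var} gives
\begin{equation}
\frac{d\ln F_{\mathrm{opt}}}{ds}=q^2\,\frac{d\ln F_{\mathrm{opt}}}{d(q^2)}=-\frac c{24}\tanh\frac s4
\end{equation}
almost everywhere. Since $F_{\mathrm{opt}}\to1$ as $s\to0$, integration proves the theorem.\qed

\subsection*{Proof of Theorem~\ref{thm:petz}}

We return to the coordinate~\eqref{eq:chart} and glue the half-planes along $ABC$ by the map~\eqref{eq:phi}. The resulting surface has a slit whose lower edge has length $b$ and whose upper edge has length $b'=b+\tau$. For $0<\theta<\pi/2$, consider on $|\zeta|>1$
\begin{equation}\label{eq:zpetz}
z=\zeta+\frac1\zeta+2i\sin\theta\,\ln\zeta\,,\qquad\frac{dz}{d\zeta}=\frac{Q}{\zeta^2}\,,\qquad Q=(\zeta-e^{-i\theta})(\zeta+e^{i\theta})\,.
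\end{equation}
On the boundary of the half $\operatorname{Re}\zeta>0$, the variable $z$ comes down the vertical line $\operatorname{Re}z=-\pi\sin\theta$. It then runs along the real axis to $2\cos\theta+2\theta\sin\theta$, returns to $\pi\sin\theta$, and descends vertically. By the argument principle this half is mapped conformally onto the region to the right of that broken line.

Reflecting in the imaginary axis, we see that~\eqref{eq:zpetz} uniformizes the glued surface, up to a translation of $z$, with
\begin{equation}\label{eq:lengths}
b=4\cos\theta-(2\pi-4\theta)\sin\theta\,,\qquad b'=4\cos\theta+(2\pi+4\theta)\sin\theta\,.
\end{equation}
The common endpoint of $A$ and $B$ corresponds to $\zeta=\infty$. The overall scale is irrelevant, and the ratio is
\begin{equation}
\theta+\cot\theta=\frac\pi2+\frac{\pi b}\tau\,.
\end{equation}
The left-hand side decreases from $\infty$ to $\pi/2$. By~\eqref{eq:chart} and~\eqref{eq:tau}, this is equation~\eqref{eq:theta}.

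Let $w$ map $\{|\zeta|>1\}\cup\{\infty\}$ conformally onto the complement of the arc $[0,1]'$ in the sphere, with the zeros of $Q$ going to the endpoints $0$ and $1$. It is a M\"obius function of $[(\zeta-e^{-i\theta})/(\zeta+e^{i\theta})]^2$, which we choose continuous in $\theta$. In particular,
\begin{equation}\label{eq:schw}
\{w,\zeta\}=-\frac{6\cos^2\theta}{Q^2}\,.
\end{equation}
Let $W_\pm$ be the restrictions of $w$ to the two half-planes. Then $\psi_*=W_+^{-1}\circ W_-$ equals $\varphi$ on $ABC$, and $W_-(D)=[0,1]'$.

The singularities are of the same two types as before: $O(y^{3/2})$ at the ends of $D$, and $O(y^2\ln y)$ at $z=\infty$. Hence $\psi_*\in\mathcal G$. Parametrizing $w(ABC)$ by $[0,1]$ as before, we obtain a curve of the form~\eqref{eq:family} with $t=0$. It depends continuously on $\theta$ and is the identity at $\theta=0$. Thus Lemma~\ref{lem:opt}(a) and the first equation of~\eqref{eq:criterion} apply.

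Any $\psi\in\mathcal G$ that equals $\varphi$ on $ABC$ is a limit of maps $\varphi\circ\chi_n$, with $\chi_n$ smooth and supported in $D$. By Lemma~\ref{lem:xi}(ii), $\xi(\psi)$ represents the recovered state on $\A(ABC)$. Equations~\eqref{eq:uhlmann} and~\eqref{eq:criterion} then give
\begin{equation}
F(\beta_\lambda)=\max_{\psi=\varphi\text{ on }ABC}|\ip\Omega{\xi(\psi)}|=|\ip\Omega{\xi(\psi_*)}|\,.
\end{equation}

We now take $v=1-f$, with $f$ from section~\ref{sec:nets}. Up to a translation, replacing $\psi$ by $\psi\circ\rho_\epsilon^{-1}$ changes $b$ to $b+\epsilon$ and keeps $b'$ fixed. By the argument following~\eqref{eq:max}, the fidelity is locally Lipschitz, and its logarithmic derivative is given almost everywhere by~\eqref{eq:var}. The Schwarzian derivative of $W_-$ is real on $D$ and is $O(z^{-3})$ at infinity. Since $v'$ is supported in $D$ and has integral $1$, integration by parts gives
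\begin{equation}\label{eq:dF}
\frac{\partial\ln F}{\partial b}\Big|_{b'}=\frac c{24\pi}\im\int_{x_0}^\infty\{W_-,z\}\,dz
\end{equation}
for any $x_0\in D$ and any path in the lower half-plane.

We integrate along $\zeta=-ir$, $r\ge1$. There $dz/d\zeta=R/r^2$ with $R=r^2-2r\sin\theta+1$. Put $G=r/\sqrt R$, so that $G'=(1-r\sin\theta)R^{-3/2}$. The chain rule for Schwarzian derivatives and~\eqref{eq:schw} give
\begin{align}
\im\int_{x_0}^\infty\{W_-,z\}\,dz&=\int_1^\infty\Big[\frac{6r^2\cos^2\theta}{R^3}+2GG''\Big]dr\notag\\
&=-\frac1{2(1-\sin\theta)}+\int_1^\infty\frac{6r^2\cos^2\theta-2(1-r\sin\theta)^2}{R^3}\,dr\,.
\end{align}
With the substitution $r=\sin\theta+\cos\theta\tan\alpha$, the last integral becomes
\begin{equation}
\frac1{\cos^3\theta}\int_{\frac\pi4-\frac\theta2}^{\frac\pi2}\big[2-4\cos(2\alpha+2\theta)\big]\cos^2\alpha\,d\alpha=\frac{\cos\theta+3\sin\theta\cos\theta+(\pi+2\theta)\sin^2\theta}{2\cos^3\theta}\,.
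\end{equation}
Adding the boundary term and using~\eqref{eq:lengths}, we find
\begin{equation}
\frac{\partial\ln F}{\partial b}\Big|_{b'}=\frac c{24\pi}\,\frac{b'\sin\theta}{4\cos^3\theta}\,.
\end{equation}
The fidelity depends only on $b/b'$, and~\eqref{eq:lengths} gives $d(b/b')/d\theta=-16\pi\cos^2\theta/b'^2$. Hence
\begin{equation}
\frac{d\ln F}{d\theta}=-\frac c6\tan\theta\,.
\end{equation}
Since $F\to1$ as $\theta\to0$, this proves the theorem.\qed

\subsection*{Proof of Corollary~\ref{cor:2d}}

A two-dimensional net carries two commuting representations $U_\pm$, with spatial translations generated by $P_+-P_-$. The product $U_+(\chi)U_-(\chi)$ moves the intervals, and each factor belongs to $\A(I)$ if $\chi$ is supported in $I$. Haag duality holds for double cones on the cylinder, and the modular group acts by opposite dilations on the two light rays~\cite{BGL,KL}. Hence $\beta_\lambda$ translates the two chiralities by $a(1+e^{\pm\pi\lambda})$, and Lemma~\ref{lem:kraus} holds with $U=U_+U_-$.

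The vectors of Lemma~\ref{lem:xi} become products $\xi_+(\Gamma_+)\otimes\xi_-(\Gamma_-)$ in the vacuum representation of the two Virasoro algebras. For the second factor, the upper and lower half-planes are exchanged. The proof of Lemma~\ref{lem:opt} applies to the independent variables $\Gamma_\pm$. The operator $e^{itT(f_L)}$ is replaced by $e^{it_+T_+(f_L)}e^{-it_-T_-(f_L)}$, with $\im t_+>0>\im t_-$. We use the curves constructed above for the first chirality, and their mirror images for the second. The overlaps multiply, which gives the two formulas, and the limits follow by expanding~\eqref{eq:theta}.

Finally, regard $g=-\ln\cos\theta$ as a function of $\tau$ at fixed $b$. With $X=\cot\theta$ we have
\begin{equation}
\frac{dg}{d\ln\tau}=\frac{X-\arctan X}{X^3}=\int_0^1\frac{y^2\,dy}{1+X^2y^2}\,,
\end{equation}
which is positive and increases with $\tau$. Since $\ln\tau$ is convex in $\lambda$, so is $g$. The sum of its values at $\pm\lambda$ is therefore smallest at $\lambda=0$.\qed

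\section{Outlook}\label{sec:outlook}

We have computed the fidelity of every rotated Petz map for adjacent intervals, and the optimum over all recovery channels. Both depend on the theory only through its central charge. The optimal strategy compresses $BC$ into $B$ by a diffeomorphism, and no use of other fields improves on it. We have not determined the fidelity of the average of the Petz maps over $\lambda$, nor whether the supremum in Theorem~\ref{thm:opt} is attained by a channel.

Both theorems have the form $F=e^{-cI/48}$, with $I=-8\ln\cos\theta$ and $I=8\ln\cosh(s/4)$. These are the minimal Loewner energies for passing through a given point~\cite{Wang} and for welding two given points~\cite{Mesikepp}. This suggests that the fidelity on an interval between the vacuum and its image under any diffeomorphism is given by the Loewner energy of the welded chord. Lemma~\ref{lem:opt}(a) is the main step towards such a statement.

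It would also be interesting to treat repeated recovery along a chain of intervals, and thermal states on a circle. In the latter case the surface is a torus, and the zero modes studied in~\cite{CFP} should enter the Riemann--Hilbert problem.

\appendix
\section{Dependence on the central charge}\label{app}

We prove Lemma~\ref{lem:c}. Unitary vacuum representations exist for all $c\ge1$ and for a discrete set of smaller values, and each is determined by $c$. In a tensor product of two of them, the product of the vacua generates the vacuum representation of central charge $c+c'$. The quantities $|g_{jk}(c)|$ and $b(c)$ do not depend on the phases of the $U(\chi_j)$, so they are multiplicative in $c$.

For the free fermion $g_{jk}(1)\ne0$, by conformal welding and the complementarity noted in section~\ref{sec:rh}. For an integer $n\ge c+1$ we have $|g_{jk}(c)|\ge|g_{jk}(c)|\,|g_{jk}(n-c)|=|g_{jk}(1)|^n>0$. Hence $-\ln|g_{jk}(c)|$ is finite, additive and non-negative. It is therefore linear on $[1,\infty)$. The values $c<1$ follow by comparing $c+1$ with $1$. This proves the first statement.

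Now let $M=\max(c+1,5)$, and assume that $|g_{jk}(1)|^{2M}>1/3$ for all $j,k$. Positivity of the Gram determinant gives, for every allowed $c'\le M$,
\begin{equation}
2\operatorname{Re}b(c')\ge|g_{01}(c')|^2+|g_{12}(c')|^2+|g_{20}(c')|^2-1>0\,.
\end{equation}
Thus $\vartheta(c')=\arg b(c')$ lies in $(-\pi/2,\pi/2)$, and it is additive as long as the sum of the arguments does not exceed $M$. A bounded solution of this restricted Cauchy equation has the form $\mu c'+\nu$ on $[1,M/2]$ and $\mu c'+2\nu$ on $[2,M]$. These intervals overlap, so $\nu=0$. The values $c<1$ follow as before. Hence $\vartheta(c)=c\,\vartheta(1)$, which together with the first statement gives $b(c)=b(1)^c$.\qed

\end{document}
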